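\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\closeremark}{\hfill$\triangleleft$}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A holomorphic path from zero Lyapunov exponents\\ to rotations of the sphere}
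\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A pseudo-rotation of the sphere is an area-preserving diffeomorphism with two fixed points and no other periodic point. Its Lyapunov exponents vanish. We prove that every smooth pseudo-rotation whose rotation number is not of bounded type is a $C^1$ limit of diffeomorphisms smoothly conjugate to rotations. The same holds on the disk for almost every rotation number. This raises Bramham's approximation theorem from the $C^0$ to the $C^1$ topology, and answers a question of Bochi and Navas for these maps.
\end{abstract}

\section{Introduction}

\subsection{Basic setting and results}

Let $S^2$ be the round sphere of area one, and let $R_\alpha$ be the rotation of angle $2\pi\alpha$ about the polar axis. A \emph{pseudo-rotation} of $S^2$ is a $C^\infty$ diffeomorphism $f$ that preserves orientation and area, has two fixed points, and has no other periodic point. On the closed disk the definition is the same, with a single fixed point.

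Blowing up the fixed points turns $f$ into a homeomorphism of the closed annulus. By theorems of Franks \cite{Fr1,Fr2}, all its orbits have the same rotation number $\alpha$, which is irrational. We call it the \emph{rotation number} of $f$.

\begin{remark}\label{r.zero}
The fixed points of a pseudo-rotation are therefore elliptic. By Katok's theorem \cite{Ka}, all Lyapunov exponents of all invariant measures vanish. Equivalently \cite{Sc},
\begin{equation}\label{e.subexp}
\lim_{n\to\pm\infty}\frac1n\log\sup_x\|Df^n(x)\|=0 .
\end{equation}
Still, $f$ may be very different from an isometry; for instance, it may be ergodic \cite{AK}.\closeremark
\end{remark}

Bochi and Navas \cite{BN} showed that a continuous matrix cocycle with uniformly subexponential growth is a limit of cocycles cohomologous to cocycles of rotations. They asked when the perturbation can be realized by a diffeomorphism, that is, when a diffeomorphism with zero exponents is close to a conjugate of an isometry. The difficulty is that the map and its derivative have to be perturbed together.

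An irrational $\alpha$ is of \emph{unbounded type} if its partial quotients are unbounded. Equivalently, there are fractions $p_n/q_n$ such that
\begin{equation}\label{e.type}
q_n\,|q_n\alpha-p_n|\longrightarrow 0 .
\end{equation}
This holds for every Liouville number and for Lebesgue almost every number.

\begin{mainthm}[Approximation by rotations; the sphere]\label{t.sphere}
Let $f$ be a pseudo-rotation of $S^2$ whose rotation number $\alpha$ is of unbounded type. For any fractions $p_n/q_n$ satisfying \eqref{e.type} there are $C^\infty$ diffeomorphisms $h_n$ such that
\[
h_n\circ R_{p_n/q_n}\circ h_n^{-1}\longrightarrow f\quad\text{in the $C^1$ topology.}
\]
\end{mainthm}

\begin{mainthm}[Approximation by rotations; the disk]\label{t.disk}
Let $f$ be a pseudo-rotation of the closed disk whose rotation number $\alpha$ is of unbounded type. Assume that $\alpha$ is Diophantine or, more generally, that $f$ is infinitely tangent to $R_\alpha$ along the boundary in some area-preserving collar coordinates. Then the conclusion of Theorem~\ref{t.sphere} holds.
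\end{mainthm}

In particular, for almost every $\alpha$, every pseudo-rotation of the disk with rotation number $\alpha$ is a $C^1$ limit of conjugates of rotations.

\medskip

To prove Theorem~\ref{t.sphere} we write $f$ as the time-one map of a Hamiltonian vector field $X$, and study the cylinders $u(s,t)$ that solve
\[
\partial_tu-X(t,u)=i\,b(t,u)\,\partial_su .
\]
Here $b$ is a positive weight, built from \eqref{e.subexp}. The loops $t\mapsto u(s,t)$ are the orbits of a periodic flow. Along them, a variation $\xi$ of $u$ follows the linearization of $X$ up to an error of size $b|\partial_s\xi|$. So we must show that this error is everywhere small compared with $|\xi|$.

The main obstacle comes from variations that look locally like $e^{\lambda s}\psi(t)$ with $\lambda\ne0$. Zero exponents do not forbid them: they solve the linear equation associated to a constant parabolic matrix. We exclude them by three global arguments: logarithmic convexity at large scale, a degree argument along the cylinders, and a maximum principle across them.

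\subsection{Earlier work}

On the circle, the question of Bochi and Navas is settled in \cite{BG,Na}. For pseudo-rotations it goes back to questions of Herman \cite{He} and Katok on whether all such maps are limits of conjugates of rotations, as the examples of Anosov and Katok are. Bramham \cite{Br} proved this on the disk in the $C^0$ topology, and pointed out the problem of stronger topologies; see also \cite{LC3}. Le Calvez had obtained $C^0$ approximation for minimal diffeomorphisms of the torus isotopic to the identity \cite{LC1}, and later gave a finite-dimensional approach to Bramham's theorem \cite{LC2}. The results in stronger topologies that we know for general pseudo-rotations require very Liouville rotation numbers: the rigidity theorems of \cite{AFLXZ}, and the $C^\infty$ approximation theorem of Bramham and Zhang \cite{BZ}, which holds on the annulus for a residual set of rotation numbers.

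The idea of obtaining periodic maps from a foliation by holomorphic cylinders, and the formula for their energy, are Bramham's. We construct the foliation directly, by a fixed point argument like the one used by Chirka \cite{Ch} for holomorphic motions. We also use the logarithmic convexity method of Agmon and Nirenberg \cite{AN}, a simple case of Yomdin's quantitative Sard theorem \cite{Yo}, and the Choquet--Deny argument \cite{CD}.

\subsection{Further questions}

We do not know whether the theorems hold for rotation numbers of bounded type. Condition \eqref{e.type} provides the length scale in Proposition~\ref{p.flat}. As in \cite{Br}, our conjugacies need not preserve area, and the angles $p_n/q_n$ differ from $\alpha$. It would be interesting to remove either restriction.

\subsection{Organization of the paper}

The weight is constructed in Section~\ref{s.weight}, and the periodic maps in Section~\ref{s.leaves}. Section~\ref{s.bounds} gives bounds that do not depend on the period. Exponential variations are excluded in Section~\ref{s.exp}, and the theorems are proved in Section~\ref{s.proofs}. Appendix~\ref{s.app} contains a lemma on the Beltrami equation.

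\section{The derivative cocycle}\label{s.weight}

\subsection{Preliminaries}\label{ss.prelim}

Let $f$ be a pseudo-rotation of $S^2$. We write $i$ for the rotation of tangent vectors by a right angle, and $\omega(v,w)=\langle iv,w\rangle$ for the area form. The complement of the poles is conformally $\C/\Z$, with $R_\alpha(u)=u+\alpha$. We call $u\in\C$ the \emph{flat coordinate}.

After an area-preserving conjugacy, the fixed points of $f$ are the poles, and $Df=DR_\alpha$ there. Join the identity to $f$ by a Hamiltonian isotopy fixing the poles, with real rotation number $\alpha$. At each pole its derivative is a path in $\mathrm{SL}(2,\R)$ homotopic to $DR_{t\alpha}$, so we can modify it to have exactly this derivative. Thus $f$ is the time-one map of a smooth Hamiltonian field $X(t,\cdot)$, which we can take $1$-periodic in $t$. In the flat coordinate, $X-\alpha$ tends to zero with all its derivatives as $|\Im u|\to\infty$.

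Let $K$ be the Hamiltonian, so that $\omega(X,\cdot)=dK$. Since $\alpha$ is the mean rotation number of the area,
\begin{equation}\label{e.flux}
\int_0^1\big(K(t,+i\infty)-K(t,-i\infty)\big)\,dt=\alpha .
\end{equation}

Let $F^t$ be the flow of $\partial_t+X$ on $\Omega:=\R/\Z\times S^2$, and let $\Phi^t_x$ be its derivative along the sphere at $x\in\Omega$. This cocycle has determinant one and, by \eqref{e.subexp}, uniformly subexponential growth.

\subsection{Existence of weights}

\begin{lemma}\label{l.weight}
For each $\eta>0$ there is a smooth function $b\colon\Omega\to(0,\infty)$ such that, for all $x$, all tangent vectors $v$ and both signs,
\begin{equation}\label{e.weight}
b(x)|v|^2\le\eta\int_0^\infty b(F^{\pm t}x)\,|\Phi^{\pm t}_xv|^2\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta:=\eta/3$. Define an increasing sequence of continuous functions by $b_0:=1$ and $b_{k+1}:=1+\delta\, T_kb_k$, where
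\[
T_kb(x):=\min_{\pm}\ \min_{|v|=1}\int_0^kb(F^{\pm t}x)\,|\Phi_x^{\pm t}v|^2\,dt .
\]
We claim that its limit $b_\infty$ is everywhere infinite. Granting this, compactness gives $k$ with $b_k\ge2$. Then $b_k\le1+\delta T_kb_k$ implies $b_k\le2\delta T_kb_k$, and a smooth approximation of $b_k$ satisfies \eqref{e.weight}.

Suppose that $b_\infty(x)<\infty$. Taking a limit of minimizers, we find a sign and a unit vector $v$ such that
\begin{equation}\label{e.binfty}
b_\infty(x)\ge\delta\int_0^\infty b_\infty(F^{\pm t}x)\,|\Phi_x^{\pm t}v|^2\,dt .
\end{equation}
The two signs are symmetric, so assume it is $+$. Subexponential growth gives $\int_0^Tb_\infty(F^tx)\,dt\le e^{o(T)}$. Put
\[
M(t):=b_\infty(F^tx)\,(\Phi^t_x)^*\Phi_x^t,\qquad M_-(t):=\int_0^tM,\qquad M_+(t):=\int_t^TM .
\]
Since $\det M\ge1$, we have $1\le\det M_\pm(t)\le e^{o(T)}$ for $1\le t\le T-1$. For almost every $t$, the inequality \eqref{e.binfty} at the point $F^tx$ gives a sign and a vector $w\ne0$ with $\langle M(t)w,w\rangle\ge\delta\langle M_\pm(t)w,w\rangle$. Hence
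\[
\frac{d}{dt}\log\frac{\det M_-}{\det M_+}=\tr(M_-^{-1}M)+\tr(M_+^{-1}M)\ge\delta .
\]
Integration yields $\delta(T-2)\le o(T)$, which is absurd.
\end{proof}

We fix $\eta\in(0,1)$ and such a weight $b$ until Section~\ref{s.proofs}.

\section{Periodic approximations}\label{s.leaves}

In this section the integers $p$ and $q\ge1$ are fixed. Points of $\R^2$, or of the cylinder $\cZ:=\R\times\R/q\Z$, are denoted by $z=(s,t)$.

\subsection{Preliminaries}

Consider the operator $D:=\partial_t-ib\,\partial_s$, where $b$ is a function on $\cZ$ with values in a compact interval of $(0,\infty)$. The equation $Dw=0$ is a Beltrami equation, so its solutions are holomorphic in a quasiconformal coordinate. Our reference for quasiconformal maps and elliptic regularity is \cite{AIM}. The next lemma is proved in Appendix~\ref{s.app}.

\begin{lemma}\label{l.linear}
There are $C,\vartheta>0$, depending only on the bounds for $b$, with the following property. For each bounded $h\colon\cZ\to\C$ and each $z_0$, the equation $D\beta=h$ has a solution with $\beta(z_0)=0$ and
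\[
|\beta(z)-\beta(z')|\le Cq\,\|h\|_\infty\max(d,d^\vartheta),\qquad d:=|z-z'|/q .
\]
Moreover, a solution of $D\beta=0$ on $\cZ$ with $\Re\beta\le \mathrm{const}\cdot(1+|s|)$ is constant.
\end{lemma}

If $|Dw|\le C|w|$, we can solve $D\beta=Dw/w$, and then $D(we^{-\beta})=0$. This is the similarity principle, which also holds locally. We will use the following consequences.
\begin{itemize}
\item[(P1)] Unless $w\equiv0$, the zeros of $w$ are isolated and have positive index. So $w$ has no zero between two circles $\{s=\mathrm{const}\}$ on which its winding number is zero. If $w$ is a locally uniform limit of zero-free functions, then it is zero-free or identically zero.
\item[(P2)] Suppose that $w$ is zero-free on $\cZ$, has winding number zero, and grows at most exponentially. Then $\log w-\beta$ is constant, so $\log w$ has the modulus of continuity of Lemma~\ref{l.linear}.
\end{itemize}

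\subsection{The foliation}

A \emph{leaf} is a smooth map $u\colon\R^2\to\C$ of at most linear growth such that, in the flat coordinate,
\begin{equation}\label{e.floer}
\partial_tu-X(t,u)=i\,b(t,u)\,\partial_su,\qquad u(s,t+q)=u(s,t)+p .
\end{equation}
Along a leaf, $D$ is formed with $b(t,u(s,t))$, and we write $V:=\partial_su$. The linearization of \eqref{e.floer} has the form $D\xi=A\xi$, with $A$ real-linear. Let $E_u$ consist of $0$ and of those solutions $\xi$ on $\cZ$ that satisfy the hypotheses of (P2).

\begin{proposition}\label{p.leaves}
\begin{enumerate}
\item Given $z_0$ and $u_0$, exactly one leaf satisfies $u(z_0)=u_0$.
\item Each leaf goes from one pole to the other, and in the round metric
\begin{equation}\label{e.energy}
\int_\cZ b\,|V|^2\,ds\,dt=\eps:=|q\alpha-p| .
\end{equation}
\item $E_u$ is a real plane containing $V$. The maps $H_z\colon u(0)\mapsto u(z)$ are $C^1$ diffeomorphisms of $\C$, with derivative $\xi(0)\mapsto\xi(z)$, $\xi\in E_u$.
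\item $H_{(0,1)}$ induces a $C^1$ diffeomorphism $g$ of $S^2$ such that $g^q=\mathrm{id}$, and $Dg=DR_{p/q}$ at the poles.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Existence.} Write $u=tp/q+v$, with $v$ defined on $\cZ$. The equation becomes $Dv=X(t,u)-p/q$, where the right side is bounded. Freeze $u$ in the coefficients and solve by Lemma~\ref{l.linear}, with the value at $z_0$ prescribed. This defines a self-map of a convex set of functions that is compact for locally uniform convergence. It is continuous by the uniqueness part of the lemma. The Schauder--Tychonoff theorem gives a fixed point, which is smooth by elliptic regularity. For the same reasons, all leaves have a common modulus of continuity and common bounds on their derivatives, which for now depend on $q$.

\emph{The ends.} Let $u_j$ be leaves such that $u_j(0)$ tends to a pole. By uniqueness in Lemma~\ref{l.linear},
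\begin{equation}\label{e.pole}
u_j(s,t)-u_j(0)\longrightarrow\alpha t+k\,(B(t)-is),\qquad k:=\frac{p-q\alpha}{B(q)},
\end{equation}
with all derivatives. Here $B(t)$ is the integral of $b$ along that pole from time $0$ to time $t$.

Write $\omega=d\big(a(\Im u)\,d\Re u\big)$, where $a$ decreases from $1$ to $0$. The action
\[
\int_0^q\big(a(\Im u)\,\partial_t\Re u+K(t,u)\big)\,dt
\]
is a bounded function of $s$, with derivative $\int\omega(V,\partial_tu-X)\,dt=\int b|V|^2dt$. So the energy is finite. If $\Im u(s_j,0)$ were bounded along a sequence $s_j\to\pm\infty$, translates of $u$ would converge to a leaf independent of $s$. That would be a periodic orbit other than the poles. Hence $u$ tends to a pole at each end. The sign of $k$ is the same at both poles, so by \eqref{e.pole} the two ends go to different poles. Now \eqref{e.energy} follows from \eqref{e.flux}.

\emph{Uniqueness.} Let $u,u'$ be leaves and put $w_h(s,t):=u(s+h,t)-u'(s,t)$. Then $|Dw_h|\le C|w_h|$. At each end, \eqref{e.pole} gives $\nabla w_h\to0$ and $w_h-w_{h'}\to-ik(h-h')$. So, except for at most two values of $h$, the function $w_h$ tends to zero at neither end. It then has winding number zero on circles arbitrarily far out at both ends, and is zero-free by (P1). Letting $h\to0$, we find that $u-u'$ either vanishes identically, or is zero-free with winding number zero.

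\emph{Differentiability.} Let $\xi,\xi'$ be nonzero elements of $E_u$. Since $A\to0$ at the ends, (P2) and Lemma~\ref{l.linear} show that the oscillation of $\log(\xi/\xi')$ on the circles tends to zero there. Arguing as above, $\xi+c\xi'$ is zero-free with winding number zero for all but at most two real $c$. By (P1) it lies in $E_u$ for every $c$. Thus $E_u$ is a vector space, and evaluation at any point is injective on it.

Now let distinct leaves $u_j',u_j''$ converge to $u$. By (P2), the functions $(u_j'-u_j'')/|u_j'(0)-u_j''(0)|$ subconverge to an element of $E_u$. This element is determined by its value at $0$, which can be any unit vector. So $E_u$ is a plane, and $H_z$ is strictly differentiable at every point, with the stated derivative. Hence it is $C^1$. Translations in $s$ show that $V\in E_u$; in particular $V$ has no zeros.

\emph{The periodic map.} The set of leaves is invariant under $u\mapsto u+1$ and $t\mapsto t+1$. So $H:=H_{(0,1)}$ descends to $\C/\Z$, and $H^q=H_{(0,q)}$ is the translation by $p$. As $|\Im u|\to\infty$ we have $H(u)-u\to p/q$ by \eqref{e.pole}. Also $DH(u)\to\mathrm{Id}$, because $A\to0$. Therefore the extension to the poles is $C^1$, with derivative $DR_{p/q}$.
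\end{proof}

\section{Bounds independent of the period}\label{s.bounds}

From now on $(p,q)=(p_n,q_n)$ satisfies \eqref{e.type} and $n$ is large, so that $\eps\le1/q$. We usually omit the index $n$. Constants do not depend on $n$ or on the leaf, and $o(1)$ refers to $n\to\infty$, uniformly over the leaves.

\subsection{Univalence}

In this subsection we use the flat coordinate. The set $\Sigma:=\{(t,u(s,t))\}$ is a properly embedded plane in $\R\times\C$. It is transverse to $\partial_t+X$, because $V\ne0$. It separates the space, so each orbit meets it at most once.

Given $z_0=(s_0,t_0)$, let $\tilde u(s,t)$ be the position at time $t_0$ of the orbit through $(t,u(s,t))$. We have just seen that $\tilde u$ is injective. Its partial derivatives are the images of $V$ and $ibV$ under the derivative of the flow. So it is quasiconformal on the disk $B(z_0,r)$, with dilatation bounded in terms of $r$. Put
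\[
\rho:=\max_{|z-z_0|\le1}|\tilde u(z)-\tilde u(z_0)| .
\]
By the distortion theorems for quasiconformal maps, $\tilde u(B(z_0,1))$ contains the disk of radius $c\rho$ about $u(z_0)$. Moreover the maps $(\tilde u(z_0+\cdot)-\tilde u(z_0))/\rho$ are uniformly H\"older on compact sets, and their limits are injective.

\begin{lemma}\label{l.rho}
We have $\rho=o(1)$, uniformly in $z_0$.
\end{lemma}

\begin{proof}
Suppose that $\rho\ge\rho_0>0$ along a sequence. The round area of $\tilde u(B(z_0,1))$ equals $\int_{B(z_0,1)}b|V|^2\le\eps$. So $u(z_0)$ approaches the poles, where the flow is close to the translation with speed $\alpha$.

Fix consecutive convergents $p'/q'$ and $p''/q''$ of $\alpha$, with denominators at least $2$, such that $|q'\alpha-p'|$ and $|q''\alpha-p''|$ are less than $c\rho_0/2$. For large $n$, the orbit through $(t_0,u(z_0))$ is within $c\rho$ of $u(z_0)+p'$ at time $t_0+q'$. So it crosses $\Sigma$ and later crosses $\Sigma+(q',p')$. These two planes are then distinct, hence disjoint by Proposition~\ref{p.leaves}(1). It follows that the translation $(q',p')$ sends the forward side of $\Sigma$ strictly into itself. The same holds for $(q'',p'')$.

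For large $n$ the fraction $p/q$ lies between the two convergents. So a multiple of $(q,p)$ is a positive integer combination of these two translations. But $(q,p)$ preserves $\Sigma$, a contradiction.
\end{proof}

Thus the leaves are uniformly H\"older on unit disks, and all their derivatives are bounded independently of $n$. Let $\gamma(t)$ be the orbit through $(t_0,u(z_0))$. The functions $U:=(u-\gamma)/\rho$, centered at $z_0$, are bounded on compact sets and solve linear equations with uniformly smooth coefficients. They therefore subconverge with all derivatives. Any limit is injective on the line $t=t_0$, so its $s$-derivative is zero-free by (P1). By compactness,
\begin{equation}\label{e.koebe}
|V(z_0)|\le C\rho,\qquad|\partial^kV|\le C_k|V| .
\end{equation}

If $\xi\in E_u$ is independent of $V$, then $\zeta:=\xi/V=x+i\tau$ takes no real value. It satisfies
\begin{equation}\label{e.zeta}
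D\zeta=\nu\,\Im\zeta,\qquad\nu=\nu_1+i\nu_2:=\big(A(iV)-iAV\big)/V .
\end{equation}
Eliminating $x$, we obtain
\begin{equation}\label{e.tau}
\partial_t\big(b^{-1}(\partial_t\tau-\nu_2\tau)\big)+\partial_s\big(b\,\partial_s\tau-\nu_1\tau\big)=0 .
\end{equation}
Harnack's inequality and \eqref{e.zeta} now give $|\partial^k\zeta|\le C_k|\tau|$ for $k\ge1$.

\subsection{The round metric}\label{ss.round}

From here on we regard leaves as maps $\cZ\to S^2$, and use the round metric and its connection $\nabla$. The logarithm of the conformal factor has bounded derivatives in the flat coordinate. So the estimates above give $|V|=o(1)$ and
\begin{equation}\label{e.harnack}
|\nabla\xi|\le C_0|\xi|,\qquad|\nabla^k\xi|\le C_k|\xi|\qquad(\xi\in E_u).
\end{equation}
They also show that, for a basis $\xi_1,\xi_2$ of $E_u$, all derivatives of
\[
\phi:=\log|\omega(\xi_1,\xi_2)|
\]
are bounded. By \eqref{e.harnack}, $|V|^2$ at a point is at most a constant times its integral over the unit disk around that point. So, with $m(s):=\max_t|V(s,t)|$,
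\begin{equation}\label{e.m}
\int_\R m^2\,ds\le C\eps,\qquad\int_0^q|V(s,t)|^2\,dt\le C\eps .
\end{equation}

Define
\[
\cD\xi:=\nabla_t\xi-\nabla_\xi X-ib\,\nabla_s\xi,\qquad\cL\xi:=-i(\nabla_t\xi-\nabla_\xi X)=b\,\nabla_s\xi-i\cD\xi .
\]
The linearized equation reads $\cD\xi=i\,db(\xi)V$. Each term of $[\nabla_s,\cD]\xi$ is a smooth tensor applied to $V$ and to $\xi$ or $\nabla_s\xi$. Consequently, for $\xi\in E_u$ and $k\ge1$, the quotient $\zeta_k:=\nabla_s^k\xi/V$ satisfies
\begin{equation}\label{e.zetak}
D\zeta_k=\nu\,\Im\zeta_k+O(|\xi|),
\end{equation}
and the derivatives of the error are also $O(|\xi|)$.

Since $X$ has zero divergence, $\cL$ is symmetric in $L^2(dt)$ on each circle. Hence every field $\xi$ along $u$ satisfies
\begin{equation}\label{e.sym}
\frac d{ds}\langle\cL\xi,\xi\rangle_{L^2}=2\langle\cL\xi,\nabla_s\xi\rangle_{L^2}+O(m)\,\|\xi\|_{L^2}^2 .
\end{equation}

\subsection{Limit solutions}

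Take indices $n\to\infty$, leaves $u_n$, points $z_n$, and fields $\xi_n\in E_{u_n}$ with $|\xi_n(z_n)|=1$. Move $z_n$ to the origin, and trivialize the tangent bundle by parallel transport, first in $t$ and then in $s$. Along a subsequence, $u_n$ converges to an orbit of $F^t$. The fields $\xi_n$ converge with all derivatives on compact sets to a zero-free solution on $\R^2$ of
\begin{equation}\label{e.frozen}
\partial_t\xi=a(t)\xi+ib(t)\,\partial_s\xi .
\end{equation}
Here $a(t)$, which has zero trace, and $b(t)$ are the values of $\nabla X$ and $b$ along that orbit.

Let $\cN$ be the set of all these limits, and let $\cV\subset\cN$ consist of the limits of multiples of $V$. By a diagonal argument, both sets are compact (we keep track of the orbits), and both are invariant under translation followed by normalization. Three simple facts will be used.
\begin{itemize}
\item[(L1)] Along a further subsequence, any $\xi\in\cN$ comes with a $V\in\cV$ over the same orbit. By (P1), they are either proportional or nowhere parallel.
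\item[(L2)] If $V\in\cV$ and $h\ne0$, then $\int_0^hV(s,0)\,ds\ne0$. This is the injectivity of the limits of $U$. Indeed, by Lemma~\ref{l.rho} the flat and parallel frames differ in the limit by a factor independent of $s$.
\item[(L3)] Derivatives and translates in $s$ of solutions of \eqref{e.frozen} are solutions. Let $\xi'$ be a solution and $\xi$ a zero-free one, and suppose that $\xi'/\xi$ takes a real value $\lambda$. By (P1), either $\xi'/\xi\equiv\lambda$, or $\xi'/\xi$ covers a neighborhood of $\lambda$. In the second case, so does every function sufficiently close to it on compact sets.
\end{itemize}

\section{Absence of exponential solutions}\label{s.exp}

The goal of this section is Proposition~\ref{p.noexp}: no element of $\cN$ has the form $e^{\lambda s}\psi(t)$ with $\lambda\in\R\smallsetminus\{0\}$. We use the length $S:=\min(q^2,\sqrt{q/\eps})$. By \eqref{e.type},
\[
q=o(S),\qquad S\eps=o(1),\qquad S\le q^2 .
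\]

\subsection{The large scale}

\begin{proposition}\label{p.flat}
For nonzero $\xi\in E_u$, the oscillation of $\log|\xi|$ on any subcylinder of length $S$ is $o(S)$, uniformly. Hence the same holds for $\phi$.
\end{proposition}

\begin{proof}
The oscillation on each circle is at most $C_0q=o(S)$. So if the statement fails, then along a sequence and after a translation we have the following. There are $\gamma>0$ and $s_\pm\in[-S,S]$, on opposite sides of $0$, such that
\[
|\xi(0)|=1,\qquad|\xi(s_+,\cdot)|\ge e^{\gamma S},\qquad|\xi(s_-,\cdot)|\le e^{-\gamma S}.
\]
We will compare $\xi$ with the difference of two leaves.

Count the poles as constant leaves. By \eqref{e.harnack}, the maps $H_z$ are $e^{C_0|z|}$-bi-Lipschitz on $S^2$, and for each $t$ the vectors $V$ form a $C_0$-Lipschitz field on $S^2$. Let $r:=e^{-C_1S}$, where $C_1$ is a large constant. Let $u'$ be the leaf through $\exp(r\xi(0))$, and write $u'=\exp_uw$. For $|s|\le S$ we have $re^{-2C_0S}\le|w|\le re^{2C_0S}$. Wherever $w$ is small,
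\begin{equation}\label{e.w}
|\nabla w|\le C|w|,\qquad|\nabla_sw|\le C(|V|+|\partial_su'|),\qquad\cD w=i\,db(w)V+O(|w|^2).
\end{equation}

\emph{The difference varies slowly.} Use the inner product of $L^2(b\,dt)$ on each circle, and put
\[
N:=\|w\|^2,\qquad W:=b^{-1}\cL w,\qquad Q:=\langle W,w\rangle/N .
\]
We work where $N\le q^{-1/2}$, a range that includes $|s|\le S$. By \eqref{e.w}, $\max_t|w|\le CN^{1/2}$ and $\nabla_sw=W+Y$, with $\|Y\|\le C(m+N^{1/2})\|w\|$. So $Q$ is bounded, and $(\log N)'=2Q+o(1)$. From \eqref{e.sym},
\[
NQ'=2\|W-Qw\|^2+2\langle W-Qw,Y\rangle+O(m)N,\qquad\text{whence}\qquad Q'\ge-C(m+N).
\]
Also $\|\nabla_sw\|^2\le C/q$ by \eqref{e.m} and \eqref{e.w}. Therefore $Q=o(1)$ whenever $N=q^{-1/2}$.

Suppose that $Q(s_0)\ge\delta$ for a fixed $\delta>0$ and some $|s_0|\le S$. As long as $Q\ge\delta/2$ and $N\le q^{-1/2}$, the function $N$ grows exponentially for $s\ge s_0$. This lasts for a time $O(S)$, during which $\int(m+N)\,ds=O(\sqrt{S\eps}+q^{-1/2})=o(1)$. So $Q\ge\delta-o(1)$ until $N$ reaches $q^{-1/2}$, which is impossible. Going backwards in $s$ excludes $Q(s_0)\le-\delta$. We conclude that $|w|=re^{o(S)}$ for $|s|\le S$.

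\emph{Comparison.} Let $h:=w/(r\xi)-1$. Then $h(0)=0$. On the circle $s_+$ the function $h$ is close to $-1$, and on the circle $s_-$ it is large. The winding number of $w/\xi$ is zero, as one sees by letting $r$ decrease to $0$. So $h$ has winding number zero on both circles.

By \eqref{e.w}, for $|s|\le S$ we can write $Dh=a_1h+a_2$, with $|a_1|\le C$ and $|a_2|\le re^{3C_0S}$. Extend $a_1,a_2$ by zero, and use Lemma~\ref{l.linear} to solve $D\beta_1=a_1$ and $D\beta_2=a_2e^{-\beta_1}$ with $\beta_1(0)=\beta_2(0)=0$. For $|s|\le S$ we get $|\beta_1|\le CS$ and $|\beta_2|\le re^{CS}$, with $C$ independent of $C_1$. The function $he^{-\beta_1}-\beta_2$ is annihilated by $D$ and vanishes at $0$. If $C_1$ is large, it has winding number zero on both circles. This contradicts (P1).

Finally, the linear maps $\xi(z)\mapsto\xi(z')$ have singular values $e^{o(S)}$, which gives the assertion on $\phi$.
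\end{proof}

\subsection{Along the leaves}

We next treat the field $V$. Where it is not too small, \eqref{e.sym} controls its high derivatives. Elsewhere, the errors in \eqref{e.zetak} are summable.

For $j\in\Z$, let $\mu_j$ be the unique $\mu>0$ that equals the $L^2$ norm of $V$ on $\{|s-j|\le\mu^{-1/2}\}$. By \eqref{e.energy}, at most $C\mu^{-5/2}$ indices satisfy $\mu_j\ge\mu$. Thus
\begin{equation}\label{e.mu}
\mu_j\le Cq^{-1/2},\qquad\sum_j\mu_j^3\le C .
\end{equation}

\begin{lemma}\label{l.high}
Fix $k\ge0$, and write $V_k:=\nabla_s^kV$ and $\mu=\mu_j$. For large $n$, the $L^2$ and $L^\infty$ norms of $V_k$ on $\{|s-j|\le4^{-k-1}\mu^{-1/2}\}$ are at most $C_k\mu^{1+k/2}$.
\end{lemma}

\begin{proof}
The case $k=0$ follows from \eqref{e.harnack}. Multiply \eqref{e.sym} by the square of a cutoff $\chi(s)$, integrate by parts, and use $\cL=b\nabla_s-i\cD$. We obtain
\begin{equation}\label{e.cacc}
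\int\chi^2|\nabla_s\xi|^2\le C\int(\chi'^2+m\chi^2)|\xi|^2+C\int\chi^2|\cD\xi|^2 .
\end{equation}
Differentiating the equation for $V$ shows that $\cD V_k$ is a sum of bounded tensors applied to $V_{k_1},\dots,V_{k_l}$, where $l\ge2$, $k_i\le k$ and $\sum(k_i+1)\ge k+1$. So if the lemma holds up to order $k$, the $L^2$ norm of $\cD V_k$ is $O(\mu^{(k+3)/2})$. Now \eqref{e.cacc}, with $\xi=V_k$ and $|\chi'|\le C\mu^{1/2}$, gives the $L^2$ bound for $V_{k+1}$. Since $|\cD V_{k+1}|\le C|V_{k+1}|+C\mu^{(k+3)/2}$, the $L^\infty$ bound follows from interior elliptic estimates.
\end{proof}

Call a point $(s,t)$ \emph{shallow} if $|V(s,t)|\ge\mu_{\lfloor s\rfloor}^{200}$, and \emph{deep} otherwise. Put $\kappa:=V_1/V$ and $\kappa_2:=V_2/V=\kappa^2+\partial_s\kappa$. Let $G$ denote any of the functions
\[
G=c_1\kappa+c_2\kappa_2,\qquad c_1,c_2\in\R,\quad c_1^2+c_2^2=1 .
\]
They are bounded with all derivatives. By \eqref{e.zetak},
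\begin{equation}\label{e.G}
DG=\nu\,\Im G+O(|V|).
\end{equation}

\begin{lemma}\label{l.values}
Fix $\gamma>0$. For large $n$, the set of real values $\lambda$ of $G$ with $|\lambda|\ge\gamma$ has measure at most $q^{-40}$. Moreover,
\begin{equation}\label{e.gradG}
|\partial_sG|^2\le C_\gamma\big(|\Im G|+q^{-40}\big)\qquad\text{wherever }|\Re G|\ge\gamma .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Shallow points.} By Lemma~\ref{l.high} with $k=400$, limits of $V$ at shallow points are polynomials in $s$ of degree less than $400$. The elements of $\cV$ with this property form a compact invariant set. Suppose that one of their functions $G$ takes a nonzero real value, and choose such a value $\lambda$ of largest modulus over this set. By (L3), $c_1\partial_sV+c_2\partial_s^2V=\lambda V$ identically, which is impossible for a polynomial. So, for large $n$, the inequality $|\Re G|\ge\gamma$ at a shallow point implies $|\Im G|\ge c_\gamma>0$. In particular \eqref{e.gradG} holds at shallow points.

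\emph{Real values.} Let $\lambda$ be a real value of $G$ with $|\lambda|\ge\gamma$. By \eqref{e.pole}, $G=o(1)$ near the two ends of $\cZ$, so the zeros of $G-\lambda$ have total index zero. At one of them the Jacobian of $G$ must therefore be nonpositive. By \eqref{e.G} this Jacobian is $b|\partial_sG|^2+O(|V|\,|\partial_sG|)$, so $|\nabla G|\le C|V|$ there. We have seen that this point is deep. Hence $\lambda$ is a value of $\Re G$ at a point where $|\nabla\Re G|\le v:=C\mu_j^{200}$, with $j=\lfloor s\rfloor$.

On a unit square, such values form a set of measure $O(v^{1/2})$. To see this, cut it into $O(1/v)$ squares of side at most $v^{1/2}$, and on each of them let $P$ be the quadratic Taylor polynomial of $\Re G$. The points in question lie in the convex set $\{|\nabla P|\le Cv\}$. On this set $P$, and hence $\Re G$, oscillates by $O(v^{3/2})$.

Summing over the unit squares and using \eqref{e.mu}, we bound the total measure by $Cq\sum_j\mu_j^{100}\le q^{-40}$.

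\emph{Deep points.} Suppose that \eqref{e.gradG} fails at a deep point $z$ with a large constant, and let $d:=|\partial_sG(z)|$. Since $|V(z)|\le q^{-40}$, equation \eqref{e.G} shows that the differential of $G$ at $z$ has an inverse of norm $O(1/d)$. So $G$ covers the disk of radius $cd^2$ about $G(z)$. This disk contains an interval of real numbers of modulus at least $\gamma$, of length greater than $q^{-40}$. That is a contradiction.
\end{proof}

\begin{proposition}\label{p.affine}
Every $V\in\cV$ satisfies $\partial_s^2V=0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l.values} and (L3), each function $G$ associated to $V$ is either a real constant or takes no real value. Choosing $c_1,c_2$ so that $G(0)$ is real, we see that $V$ is annihilated by a real polynomial in $\partial_s$ of degree at most two. We must show that the minimal such polynomial has no nonzero root.

Nonzero purely imaginary roots are excluded by (L2). If there is a nonzero real root, then translates of $V$ towards one of the ends converge to an exponential. So it suffices to exclude two cases:
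\begin{itemize}
\item[(i)] $V=e^{\lambda s}\psi(t)$, with $\lambda$ real and nonzero;
\item[(ii)] the roots are not real, and have real part $\lambda\ne0$.
\end{itemize}
We assume that $\lambda>0$; otherwise the argument runs towards decreasing $s$.

Return to the leaves that converge to $V$, and restrict everything to the line $t=\mathrm{const}$ through the base point $s=0$. Put $\sigma:=\Im\kappa$. Where $\sigma\ne0$, define real functions $T,\Delta$ by $\kappa_2-T\kappa+\Delta=0$. Explicitly,
\begin{equation}\label{e.TD}
T=2\Re\kappa+\sigma'/\sigma,\qquad\Delta=\Re\kappa\,(T-\Re\kappa)+\sigma^2-\Re\kappa' .
\end{equation}
Choose a regular value $\theta\in[q^{-6},2q^{-6}]$ of $|\sigma|$. Let $\gamma>0$ be small, depending only on the limit $V$. Lemma~\ref{l.values} gives
\begin{align}
|\kappa'|&\le C(|\sigma|^{1/2}+q^{-20})&&\text{if }\Re\kappa\ge\gamma,\label{e.A}\\
|T'|+|\Delta'|&\le Cq^{-8}&&\text{if }|\sigma|\ge\theta\text{ and }\Delta\ge\gamma(1+|T|).\label{e.B}
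\end{align}
For \eqref{e.B}, apply \eqref{e.gradG} to $G=(\kappa_2-T\kappa)/\sqrt{1+T^2}$, with $T$ frozen at the point considered. Then use $\kappa_2'-T\kappa'=T'\kappa-\Delta'$ and $|T|\le C/\theta$.

Let $\ell:=\Re\kappa$ where $|\sigma|<\theta$, and $\ell:=T/2$ where $|\sigma|>\theta$. Then $2\ell$ is the derivative of $\log\big(|V|^2\max(|\sigma|,\theta)\big)$. By \eqref{e.TD}, all jumps of $\ell$ are upwards.

We claim that there is a point $s_0$ with $|\sigma(s_0)|\ne\theta$ and $\ell(s_0)\ge\lambda/2$, at which either $|\sigma|<\theta$ or $\Delta\ge2\gamma(1+|T|)$. In case (ii), take $s_0=0$. In case (i), start at $0$ and move forward as long as $|\sigma|\ge\theta$ and $\sigma'/\sigma<-\lambda/2$. Meanwhile $|\sigma|$ decays exponentially from the value $o(1)$. So $\kappa=\lambda+o(1)$ and $\kappa'=o(1)$ by \eqref{e.A}. By \eqref{e.TD}, the stopping point, or a point just after it, has the required properties.

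Now let $s$ increase from $s_0$, as long as $\ell\ge\lambda/4$ and $s\le s_0+S$. At each entry into $\{|\sigma|>\theta\}$ we have $T\ge2\Re\kappa\ge\lambda/2$ and $\kappa'=o(1)$. So $\Delta\ge2\gamma(1+|T|)$ by \eqref{e.TD}. Since $S\le q^2$, the estimate \eqref{e.B} remains in force until the next exit. Together with \eqref{e.A}, it gives $\ell'\ge-Cq^{-3}$ between the jumps.

Therefore $\ell\ge\lambda/4$ on all of $[s_0,s_0+S]$. On this interval $\log|V|$ increases by at least $\lambda S/4-C\log q$, contradicting Proposition~\ref{p.flat}.
\end{proof}

\subsection{Across the leaves}

\begin{proposition}\label{p.noexp}
No element of $\cN$ has the form $e^{\lambda s}\psi(t)$ with $\lambda\in\R\smallsetminus\{0\}$.
\end{proposition}

\begin{proof}
Suppose that $\xi=e^{\lambda s}\psi(t)$ is such an element, and let $V$ accompany it as in (L1). We first note that
\begin{equation}\label{e.Vconst}
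\partial_sV=0 .
\end{equation}
Indeed, $\omega(\psi,V)$ is affine in $s$ and has no zeros, so $\partial_sV$ is parallel to $\psi$. Now $\partial_sV$ solves $\dot v=av$, while $\psi$ solves $\dot v=av+i\lambda bv$. Nonzero solutions of these two equations cannot remain parallel.

Along a leaf, define an endomorphism $P(z)$ of the tangent plane by $P\xi=\nabla_s\xi$ for $\xi\in E_u$. Let $\Lambda(z)$ be the largest modulus of a real eigenvalue of $P(z)$, or $0$ if there is none. This function is upper semicontinuous and at most $C_0$. In the limit above, $P$ has the simple eigenvalues $0$ and $\lambda$. So along the approximating leaves, centered at $s=0$, we have $\Lambda\ge|\lambda|-o(1)$ at the base point.

\emph{A barrier.} Work on $\{|s|\le S\}$. Let $J$ be the set of integers within distance $1$ of a value of $\phi$. It has $o(S)$ elements by Proposition~\ref{p.flat}. For $j\in J$, let $v_j$ be the maximum of $|V|$ on $\{|\phi-j|\le1\}$. Since $\phi$ is Lipschitz, the unit disks around the maximum points have bounded overlap. So $\sum v_j^2\le C\eps$, and
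\[
\sum_{j\in J}(v_j+1/S)\le C\sqrt{S\eps}+o(1)=o(1).
\]
Choose $M=M_n\to\infty$ so slowly that $M$ times this sum is still $o(1)$. Define $\beta$ on $\R$ by $\beta(-\infty)=0$ and
\[
\beta'(y):=M\sum_{j\in J}\frac{v_j+1/S}{\cosh((y-j)/2)} .
\]
Then
\begin{equation}\label{e.beta}
\beta=o(1),\qquad|\beta''|\le\tfrac12\beta',\qquad\beta'(\phi)\ge\tfrac12M\,(|V|+1/S).
\end{equation}

The function
\[
\Theta:=\Lambda+\beta(\phi)-2C_0(s/S)^2
\]
attains its maximum at a point $z_n$ with $|s|\le0.8\,S$ and $\Lambda(z_n)\ge|\lambda|-o(1)$. Let $\xi_n\in E_{u_n}$ be a unit eigenvector at $z_n$ realizing $\Lambda$. Pass to a limit at these points, and call its fields and eigenvalue $\xi,V,\lambda$ again. The last two terms of $\Theta$ vary by $o(1)$ on bounded sets. So maximality and (L3) force $\partial_s\xi\equiv\lambda\xi$, and \eqref{e.Vconst} holds for this new limit.

\emph{The equation for the eigenvalue.} Near $z_n$ the eigenvalue is therefore simple. It is a smooth function $\lambda_n(z)$, and $\Lambda=|\lambda_n|$. Rescale $\xi_n$ so that $|\xi_n|=|V|$ at $z_n$, and let $\zeta=\xi_n/V$ and $\zeta_1=\nabla_s\xi_n/V$. The eigenvector is $\xi_n+xV$, where $x(z)$ is real and
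\[
\zeta_1+x\kappa=\lambda_n(\zeta+x).
\]
Here $x\to0$, $\kappa\to0$ and $\lambda_n\to\lambda$, with all derivatives. Apply $D$, using \eqref{e.zeta} and \eqref{e.zetak}. The terms containing $\nu$ cancel, and we get
\begin{equation}\label{e.eigen}
Dx=-R\,D\lambda_n+O(|V|),\qquad R=R_1+iR_2:=\frac{\zeta+x}{\lambda_n-\kappa},
\end{equation}
with the same bound on the derivatives of the error. Changing the sign of $\xi_n$ if necessary, we have $R_2\ge c>0$ near $z_n$. For real functions $y$, set
\[
\cP y:=\partial_s(bR_2\,\partial_sy)+\partial_t(b^{-1}R_2\,\partial_ty)+\partial_sR_1\,\partial_ty-\partial_tR_1\,\partial_sy .
\]
If $x,y$ are real and $Dx=-R\,Dy$, then equality of the mixed derivatives of $x$ gives $\cP y=0$. In the same way, \eqref{e.eigen} yields $\cP\Lambda=O(|V|)$.

\emph{The maximum principle.} In the limit, $R=\xi/(\lambda V)$. Take a solution $v(t)$ of $\dot v=av$ with $\omega(V,v)\equiv1$, and write $v=y\,\xi+\lambda x'V$ with real functions $y,x'$. Since $v$, $\xi$ and $V$ all solve \eqref{e.frozen}, we have $Dx'=-R\,Dy$, and so $\cP y=0$. But $y=1/\omega(V,\xi)$ is a constant multiple of $e^{-\phi}$. Consequently, at $z_n$,
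\[
\cP\phi=\Gamma+o(1),\qquad\Gamma:=R_2\big(b(\partial_s\phi)^2+b^{-1}(\partial_t\phi)^2\big).
\]
Moreover $\Gamma\ge c>0$, because $\partial_s\phi\to\lambda$. By \eqref{e.beta}, for large $n$,
\[
\cP\Theta(z_n)\ge\beta'\,\cP\phi+\beta''\,\Gamma-C(|V|+1/S)\ge(cM-C)(|V|+1/S)>0 .
\]
This is impossible at an interior maximum, since $\cP$ is elliptic and has no term of order zero.
\end{proof}

\section{Approximation by rotations}\label{s.proofs}

\subsection{The estimate for limit solutions}

\begin{proposition}\label{p.final}
Every $\xi\in\cN$ satisfies $b\,|\partial_s\xi|\le\eta\,|\xi|$.
\end{proposition}

\begin{proof}
Consider the real values taken by the functions $\partial_s\xi/\xi$, $\xi\in\cN$. By (L3), a value of largest modulus comes from an exponential, so it is zero by Proposition~\ref{p.noexp}. Applying (L3) once more, we obtain:
\begin{equation}\label{e.real}
\text{if $\partial_s\xi/\xi$ is real at some point, then $\partial_s\xi\equiv0$.}
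\end{equation}

Next, $\arg\xi$ changes by less than $\pi$ on every bounded interval in the $s$ direction. If not, let $h>0$ be the least length on which some element of $\cN$ turns by exactly $\pm\pi$. By (L3) and minimality, the quotient $\xi(s+h,t)/\xi(s,t)$ for that element is a negative constant. So $\arg\xi$ is unbounded in $s$. But $\arg V$ is bounded in $s$ by Proposition~\ref{p.affine}, and this contradicts (L1).

Now let $\xi\in\cN$, with $\partial_s\xi\not\equiv0$. By the above, $\arg\xi$ is strictly monotone and bounded in $s$. So the limits of the normalized translates of $\xi$ as $s\to\pm\infty$ are independent of $s$, by \eqref{e.real}. In particular $\partial_s\log|\xi|\to0$ at both ends of each line $t=\mathrm{const}$. Let $\psi(t)$ be a limit at $-\infty$. It is nowhere parallel to $\xi$. Up to sign, $\tau:=\Im(\xi/\psi)$ is then a positive solution of an equation of the form \eqref{e.tau}, whose coefficients are bounded and independent of $s$.

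Every positive solution of such an equation is logarithmically convex in $s$. Indeed, by Harnack's inequality each $s$-translate of a positive solution is dominated by a multiple of it. So the extremal solutions are exponential in $s$, and the Krein--Milman theorem applies. Our $\tau$ grows subexponentially in both directions, so it is independent of $s$. Then $\partial_s(\xi/\psi)$ is real and is annihilated by $D$. Hence $\partial_s\xi=k\psi$ for a real constant $k$.

The function $y(t):=\omega(\psi,\xi)$ has no zeros, and $y'=kb|\psi|^2$ by \eqref{e.frozen}. Given $t$, one of the two half-lines $I$ starting at $t$ must therefore satisfy $|k|\int_Ib|\psi|^2\le|y(t)|$. Since $\psi$ follows the derivative cocycle, \eqref{e.weight} gives
\[
|k|\,b(t)|\psi(t)|^2\le\eta\,|y(t)|\le\eta\,|\psi(t)|\,|\xi(s,t)| .\qedhere
\]
\end{proof}

\subsection{The sphere: proof of Theorem~\ref{t.sphere}}

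\begin{proof}[Proof of Theorem~\ref{t.sphere}]
Let $g_n$ be the map given by Proposition~\ref{p.leaves} for $(p_n,q_n)$. Since $|V|=o(1)$, equation \eqref{e.floer} shows that $g_n\to f$ uniformly. The derivative of $g_n$ sends $\xi(0,0)$ to $\xi(0,1)$, for $\xi\in E_u$. By Proposition~\ref{p.final} and compactness,
\[
|\nabla_t\xi-\nabla_\xi X|\le(\eta+o(1))\,|\xi| .
\]
Gronwall's inequality gives $\limsup d_{C^1}(g_n,f)\le C_X\,\eta$, where $C_X$ depends only on $X$. Letting $\eta$ tend to zero slowly with $n$, we obtain $C^1$ diffeomorphisms $g_n$ of finite order that converge to $f$ in the $C^1$ topology.

By a theorem of Palais \cite{Pa}, a $C^1$ action of a finite group on a closed manifold is $C^1$ conjugate to a smooth one. On the sphere, a smooth action preserves a conformal structure, so it is smoothly conjugate to an orthogonal action. Looking at the derivative at the poles, we find that $g_n=k_nR_{p_n/q_n}k_n^{-1}$ for some $C^1$ diffeomorphism $k_n$. It remains to take a smooth diffeomorphism $h_n$ sufficiently $C^1$-close to $k_n$.
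\end{proof}

\subsection{The disk: proof of Theorem~\ref{t.disk}}

\begin{proof}[Proof of Theorem~\ref{t.disk}]
A pseudo-rotation of the disk with Diophantine rotation number is smoothly conjugate to $R_\alpha$ near the boundary \cite{FK}. In the linearizing coordinates the invariant area form depends only on the radius, so they can be made area-preserving. Thus the first assumption of the theorem implies the second.

Identify the disk with a hemisphere, preserving area up to a constant factor, so that the collar coordinates become longitude and height. Extending $f$ by the reflection $\iota$ in the equator, we obtain a smooth pseudo-rotation of $S^2$. Make the choices of \S\ref{ss.prelim} on the hemisphere, with an isotopy infinitely tangent to $R_{t\alpha}$ along the equator, and reflect them. Then $X$ is $\iota$-invariant. Condition \eqref{e.weight} is linear in $b$, so we may replace $b$ by $b+b\circ\iota$.

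In the flat coordinate, if $u(s,t)$ is a leaf then so is $\overline{u(-s,t)}$. Hence $g_n$ commutes with $\iota$. Apply the last paragraph of the preceding proof to the finite group generated by $g_n$ and $\iota$. We obtain a conjugacy $k_n$ that preserves the hemisphere, and we approximate its restriction by smooth diffeomorphisms of the disk.
\end{proof}

\appendix

\section{Appendix: The Beltrami equation on the cylinder}\label{s.app}

\begin{proof}[Proof of Lemma~\ref{l.linear}]
Rescale so that $q=1$. There is a quasiconformal homeomorphism $\Psi\colon\cZ\to\C^*$ with $D\Psi=0$. By H\"older continuity at $0$ and $\infty$, it satisfies $|s|\le C(1+|\log|\Psi||)$. If $D\beta=0$ and $\Re\beta$ grows at most linearly, then $e^\beta\circ\Psi^{-1}$ is a zero-free Laurent polynomial that has a logarithm. So it is constant.

For existence, assume first that $h$ has compact support. The $L^2$ theory of the Beltrami equation on the Riemann sphere gives a solution with $\nabla\beta\in L^2$. Its Jacobian $J$ satisfies $|\nabla\beta|^2\le CJ+C|h|^2$. Moreover $\int J\,dt$ is the $s$-derivative of the signed area enclosed by the loop $\beta(s,\cdot)$, and this area is at most $C\int|\partial_t\beta|^2dt$ in absolute value. Integrating against $\chi:=e^{-\delta|s-s_0|}$, we obtain
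\[
\int\chi\,|\nabla\beta|^2\le C\delta\int\chi\,|\nabla\beta|^2+C\delta^{-1}\|h\|_\infty^2 .
\]
For small $\delta$, this bounds the $L^2$ norm of $\nabla\beta$ on every subcylinder of unit length by $C\|h\|_\infty$. The interior $W^{1,r}$ estimate, valid for some $r>2$, then gives the stated modulus of continuity. A general $h$ is treated by truncation and passage to the limit.
\end{proof}

\end{document}
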